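# Maximal subalgebras of the classical Lie algebras in characteristic $p\ge 7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the maximal subalgebras of the simple Lie algebras $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ and $\mathfrak{sp}(V)$ over an algebraically closed field of characteristic $p\ge7$. Together with the theorem of Premet and Stewart for the exceptional types, this solves Dynkin's problem in these characteristics for every simple Lie algebra of the form $\operatorname{Lie}(G)$. We also answer a question of Premet and Stewart: the number of conjugacy classes of maximal subalgebras is finite in type A, but can be infinite in each of the types B, C and D.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p\ge7$.

**Previous results.** Dynkin [D] classified the maximal subalgebras of the complex simple Lie algebras. In characteristic $p$, the maximal connected subgroups of the classical groups were determined by Seitz [Se] and Testerman [Ts].

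For exceptional Lie algebras in good characteristic, Herpel and Stewart [HS] showed that the Witt algebra is the only non-classical simple subalgebra, and decided when it is maximal. Premet [P2] treated the non-semisimple maximal subalgebras, and Premet and Stewart [PS] completed the classification.

For types A–D, Ten classified the non-semisimple maximal subalgebras and gave a coarse description of the semisimple ones; see [Te] and the account in [HS]. Premet and Stewart [PS, §1] left open whether the number of conjugacy classes is finite. They identified two obstacles: one must find the simple restricted modules of all filtered Hamiltonian algebras, and then all overalgebras of their images. We overcome both.

**The classification.** Let $G$ be $SL(V)$ with $p\nmid\dim V$, or $Sp(V)$, or $SO(V)$ with $\dim V\ge5$. Then $\mathfrak g=\operatorname{Lie}G$ is simple and contains no nonzero scalars.

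Put $O_d=k[y_1,\dots,y_d]/(y_i^p)$ and $W_d=\operatorname{Der}O_d$. Let $\int f$ be the coefficient of $y^{\rm top}=\prod y_i^{p-1}$ in $f$. Let $U$ be an orthogonal or symplectic space, with Lie algebra $\mathfrak{cl}(U)$. Give $U\otimes O_d$ the form $(v,v')\int ff'$, and let $D\in W_d$ act as $D+\frac12\operatorname{div}D$. For $d\geq1$ we call
$$\mathfrak w(U,d)=(\mathfrak{cl}(U)\otimes O_d)\rtimes W_d\ \subset\ \mathfrak{cl}(U\otimes O_d)$$
a *wreath subalgebra*. It is the normaliser of $O_d$.

A simple algebra $S$ of Cartan type, graded or not, acts on a divided power algebra $O=O(m;\underline n)$ of dimension $p^N$. A nontrivial simple restricted module for its minimal $p$-envelope is *exceptional* if it is not coinduced from the standard subalgebra. It is a *function module* if it is a composition factor of $O$ or $O^*$.

**Theorem A.** *The maximal subalgebras of $\mathfrak g$ are exactly the following.*

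**(A)** *$\operatorname{Lie}X$, for $X$ a maximal connected subgroup of $G$, with two exclusions: $X$ is simple and $V$ is its Steinberg module; or $X$ has type $A_1$ and $V$ is its simple module of highest weight $p-2$.*

**(B)** *The wreath subalgebras $\mathfrak w(U,d)$, with two exclusions: $U$ is an orthogonal plane; or $(p,d,\dim U)=(7,1,1)$.*

**(C)** *The normalisers $N_{\mathfrak g}(S)$, where $S\subset\mathfrak g$ is simple of Cartan type, the $S$-module $V$ is not self-dual if $\mathfrak g=\mathfrak{sl}(V)$, and $V$ or $V^*$ appears below.*

| | $S$ | module |
|---|---|---|
| C1 | $W_N$, $N\ge2$ | $O/k$, with $\mathfrak g=\mathfrak{sl}_{p^N-1}$ |
| C2 | $W(1;N)$, $N\ge1$ | $O/k$, with $\mathfrak g=\mathfrak{sp}_{p^N-1}$ |
| C3 | the simple algebra of a volume form $\omega$ on $O_N$, $N\ge2$ | the function module, with $\mathfrak g=\mathfrak{so}_{p^N-2}$ if $\omega$ is exact and $\mathfrak{so}_{p^N-1}$ otherwise |
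| C4 | $W(m;\underline n)$ | the exact $j$-forms $B^j$, $2\le j\le m-1$ |
| C5 | any Hamiltonian algebra in $2r$ variables | the modules $P^j_a$ of §3.5, $2\le j\le r$ |
| C6 | any contact algebra | any exceptional module other than a function module |

Contact algebras are graded, and their exceptional modules are described by Holmes [Ho] and Hu [Hu]. Our proofs do not use that description.

**Theorem B.** *If $p\nmid n$, then $\mathfrak{sl}_n$ has finitely many conjugacy classes of maximal subalgebras. Each of*
$$\mathfrak{so}_{5(p^6-2)},\qquad \mathfrak{sp}_{2(p^4-1)},\qquad \mathfrak{so}_{5(p^6-1)},$$
*of types B, C and D respectively, has infinitely many.*

We do not treat $p\le5$, or type A with $p\mid\dim V$.

Section 3 develops the representation theory we need. Section 4 shows that every maximal subalgebra is on the list, and Sections 5–7 prove the converse. Section 8 proves Theorem B.

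## 2. Preliminaries

### 2.1. Quoted results

Here $\tilde X$ is a simply connected semisimple group, with Lie algebra $\tilde{\mathfrak s}$ and simple modules $V(\mu)$.

**(Q1)** A simple Lie algebra is of Cartan type or is *classical*, that is, $\tilde{\mathfrak s}$ modulo its centre for some simple $\tilde X$ [PSt]. In the latter case its derivation algebra is the Lie algebra of the adjoint group. Central extensions of $\tilde{\mathfrak s}$ split [vdK].

**(Q2)** A finite-dimensional associative or Lie algebra with nonzero multiplication, and no proper nonzero ideal stable under all derivations, has the form (simple algebra)$\,\otimes\,O_d$ [B].

**(Q3)** The simple restricted $\tilde{\mathfrak s}$-modules are the $V(\mu)$ with $\mu$ restricted (Curtis). Their sets of weights are as in characteristic $0$ [P1]. For $\tilde X$ simple, none is a tensor product of two nontrivial modules [Se, (1.6)].

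**(Q4)** A maximal connected subgroup of $G$ is parabolic, the connected stabiliser of a nondegenerate subspace, a tensor product of two classical groups, or simple with $V$ irreducible and restricted [Se, LS].

**(Q5)** If $Y$ is an exceptional group with Coxeter number $h$, a maximal subalgebra of $\operatorname{Lie}Y$ is the Lie algebra of a maximal connected subgroup, or is $W_1$ with $p=h+1$, or is semisimple with socle $\mathfrak{sl}_2\otimes O_1$ [PS].

### 2.2. Coinduction

Modules over restricted Lie algebras are restricted unless we say otherwise. Let $\mathfrak q\subset\mathfrak a$ be a restricted subalgebra of codimension $c$. Put $\operatorname{Coind}U=\operatorname{Hom}_{u(\mathfrak q)}(u(\mathfrak a),U)$. Then $A=\operatorname{Coind}k\cong O_c$, and its maximal ideal satisfies $\mathfrak m/\mathfrak m^2=(\mathfrak a/\mathfrak q)^*$.

We use the following standard consequences of the PBW theorem, Frobenius reciprocity and Nakayama's lemma.

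* $E=\operatorname{Coind}U$ is free over $A$, with fibre $E/\mathfrak mE=U$. No nonzero submodule lies in $\mathfrak mE$, and $y^{\rm top}E$ generates $E$.
* An $\mathfrak a$-module with a compatible $A$-module structure is coinduced from its fibre.
* If $e\notin\mathfrak q$ and $e^{[p]}=0$, then $E$ is free over $k[e]/(e^p)$.
* A simple module $V$ is coinduced from a proper subalgebra if and only if $\mathfrak a$ normalises a commutative subalgebra $A\ne k$ of $\operatorname{End}V$. Any such $A$ has the form $\operatorname{Coind}k$.

In the last situation we call $V$ *imprimitive*.

**Lemma 2.1.** *Let $\mathfrak a\subset\mathfrak g$ be restricted and irreducible, with $V=\operatorname{Coind}U$ and $\mathfrak q\ne\mathfrak a$. Then $\mathfrak g\ne\mathfrak{sl}(V)$. If $A$ consists of self-adjoint operators, then $\mathfrak a$ lies in a wreath subalgebra. This holds if the fibre $U^\dagger$ of $V^*$ is isomorphic to $U$.*

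*Proof.* The first claim holds because $p\mid\dim V$. If $A$ is self-adjoint, the form on $V$ is $\int$ composed with a nondegenerate $A$-bilinear form. Since $A$ is local artinian and $p\ne2$, that form is constant in a suitable basis. Thus $N_{\mathfrak g}(A)$ is a wreath subalgebra.

An isomorphism $U\cong U^\dagger$ gives an $A$-linear module isomorphism $V\to V^*$. By Schur's lemma it is proportional to the form. ∎

### 2.3. Two lemmas on algebraic groups

Let $\tilde X$ be simple with highest root $\theta$, and let $\mu\ne0$ be restricted.

**Lemma 2.2.** *Let $Y$ be the image of $\tilde X$ in $GL(V)$, where $V=V(\mu)$.*

1. *If $e_\theta^2V=0$, then $\langle\mu,\theta^\vee\rangle=1$. In particular $\mu$ is a fundamental weight $\varpi_i$.*
2. *Suppose $\operatorname{Lie}Y$ contains no nonzero scalars, and contains $z\ne0$ with $z^2=0$. Then $e_\theta^2V=0$. If $\operatorname{rk}z\le2$, then either $Y$ is $SL(V)$, $Sp(V)$ or $SO(V)$, or $\operatorname{rk}z=2$ and $(Y,\dim V)$ is $(B_3,8)$ or $(G_2,7)$.*

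*Proof.* (1) The eigenvalues of $h_\theta$ lie in $\{0,\pm1\}$. If $\langle\mu,\theta^\vee\rangle\ge2$, then $2$ or $3$ is an eigenvalue by (Q3).

(2) The closed cone $\{x:x^2=0,\ \operatorname{rk}x\le\operatorname{rk}z\}$ contains a Borel-stable line. As $\operatorname{Lie}Y$ has trivial centre, this line is $ke_\theta$.

The rank of $e_\theta$ is at least the size of the orbit of $\mu=\varpi_i$ under the stabiliser of $\theta$ in the Weyl group. If this size is at most $2$, then $\alpha_i$ is either not orthogonal to $\theta$, or is isolated among the simple roots orthogonal to $\theta$. The Dynkin diagrams now give the list. ∎

The next proof restricts to Levi summands, as in Carlson and Nakano's study of simple endotrivial modules [CN].

**Lemma 2.3.** *Let $\tilde X$ have rank at least $2$, and let $V$ be a direct sum of copies of $V(\mu)$. Suppose each simple root vector $e_\alpha$ has a conjugate $e$ whose centraliser in $\tilde{\mathfrak s}$ maps into $[e,\operatorname{End}V]$. Then $V(\mu)$ is the Steinberg module.*

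*Proof.* We may take $e=e_\alpha$. An element $h\in\ker d\alpha$ acts as the scalar $\nu(h)$ on $\bigoplus_iV_{\nu+i\alpha}$. It is a commutator with $e_\alpha$, so it has trace zero on each Jordan block of $e_\alpha$ in that space. Hence:

(∗) if such a block has size less than $p$, then $\nu\in\mathbb F_p\alpha$ modulo $p$.

Write $\mu_\alpha=\langle\mu,\alpha^\vee\rangle$, and suppose $\mu_\alpha<p-1$. The string through $\mu$ has blocks of size $\mu_\alpha+1$, so $\mu\equiv c\alpha$ with $c\ne0$.

Take $\beta$ adjacent to $\alpha$, and put $s=-\langle\alpha,\beta^\vee\rangle$ and $s'=-\langle\beta,\alpha^\vee\rangle$. The roots $\alpha,\beta$ are independent modulo $p$. So (∗) for $\beta$ forces $\mu_\beta=p-1$. Thus $cs\equiv1$ and $\mu_\alpha\equiv2/s$.

If $s=1$, then $\mu_\alpha=2$ and $s'\le3$. If $s>1$, then $s'=1$ and $\mu_\alpha\le p-3$. In both cases the $\alpha$-string through the weight $\mu-\beta$ has at most $\mu_\alpha+s'+1<p$ weights. Since $\mu-\beta\notin\mathbb F_p\alpha$, this contradicts (∗). ∎

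## 3. Modules for algebras of Cartan type

### 3.1. The setting

The structural facts in this subsection are from [St, Chs. 4, 6, 7] and [Sk].

The algebra $O=O(m;\underline n)\cong O_N$ has top monomial $x^{(\tau)}$, where $\tau_i=p^{n_i}-1$ and $N=\sum n_i$. Put $W=\bigoplus O\partial_i$, and let $\Omega$ be the corresponding de Rham complex. Let $\hat O$ be the completed divided power algebra in $m$ variables.

A simple algebra $S$ of Cartan type is one of the following:

* the algebra $W$ (type W);
* the graded contact algebra, with $m=2r+1$ (type K);
* the last term of the derived series of $\tilde S=\{D\in W:D\omega=0\}$, where $\omega$ is a volume form with $m\geq3$ (type S), or a symplectic form with $m=2r$ (type H).

In the last case $\omega\in u\Omega$, where $u\in\hat O$, $u^p=1$, $u^{-1}du\in\Omega^1$, and either $u=1$ or $u\notin O$. Over $\hat O$, a symplectic form has Darboux coordinates.

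Give each $x_i$ degree $1$, except that $x_m$ has degree $2$ in type K. Put $\ell=\deg x^{(\tau)}\ge6$. Subscripts $(i)$ denote the resulting descending filtrations.

The last term $\bar S$ of the derived series of $\operatorname{gr}S$ is the graded simple algebra of the same type. In types W, S, H, K respectively:

* $\bar S_0$ is $\mathfrak{gl}_m$, $\mathfrak{sl}_m$, $\mathfrak{sp}_{2r}$, $\mathfrak{csp}_{2r}$, with natural module $T=\bar S_{-1}$;
* the top degree of $\bar S$ is $\ell-1$, $\ell-2$, $\ell-3$, and at least $\ell-3$.

Always $\dim S\ge p^N-2$. In types H and K, $\dim S\le p^N$.

The algebra $\operatorname{Der}\bar S$ is the normaliser of $\bar S$ in the $p$-closure of $W$. Its degree zero part is $\mathfrak{gl}_m$ or $\mathfrak{csp}_{2r}$. Its negative part has dimension $N$ and is the $p$-closure of $\bar S_{<0}$, obtained by adjoining the $\partial_i^{p^j}$ with $0<j<n_i$.

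Let $L$ be the $p$-closure of $S$ in $\operatorname{Der}O$. It is the minimal $p$-envelope. The *standard subalgebra* $L_0=L_{(0)}$ is the stabiliser of $\mathfrak m$, and $O=\operatorname{Coind}_{L_0}^Lk$.

Suppose $L\subset M\subset\operatorname{Der}S$, and let $M_0$ consist of the elements of $M$ preserving the filtration. Since $\operatorname{gr}M\subset\operatorname{Der}\bar S$,
$$M=L+M_0,\qquad L\cap M_0=L_0,\qquad M/S\text{ is solvable}.\tag{1}$$

A simple $L_0$-module $U$ is killed by $L_{(1)}$ and is simple over $\bar S_0$. Filter $E=\operatorname{Coind}U$ by $E_{(i)}=O_{(i)}E$. By the PBW theorem (compare [FSW]), $\operatorname{gr}E$ is the tensor field module $O\otimes U$, with
$$D(f\otimes v)=D(f)\otimes v+fJ(D)v .$$
Here $J(D)\in O\otimes\bar S_0$ is the Jacobian of $D$, taken along the contact distribution in type K. Every nonzero graded $\bar S$-submodule contains $1\otimes U$.

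Every simple $L$-module embeds in some such $E$. The subspace $E_{(\ell)}$ is simple over $L_0$ and generates $E$. Therefore
$$V\cap E_{(\ell)}=0\quad\text{for every proper submodule }V\subset E.\tag{2}$$

### 3.2. Size and a non-vanishing lemma

**Lemma 3.1.** *A nontrivial $L$-module has dimension at least $\frac47p^N$. A proper restricted subalgebra of $L$ has codimension at least $N$.*

*Proof.* Since $S$ is perfect, we may assume that the module $V$ is simple. Embed it in $E$. A nonzero element of $S_{(\ell-3)}$ acts nontrivially, so there is $0\ne w\in V\cap E_{(\ell-3)}$.

Identify $O$ with $O_N$ and put $\xi_i=\partial/\partial y_i$. As $\mathfrak m^4w=0$, the $\mathfrak m$-adic leading term of $w$ is
$$q_w(\xi)\,y^{\rm top},\qquad \deg q_w\le3,\tag{3}$$
where $q_w$ is homogeneous with coefficients in $U$. The space of $\mathfrak m$-adic leading terms of $V$ is stable under all $\xi_i$. Counting the derivatives of a leading monomial of (3) gives $\dim V\ge(p-3)p^{N-1}$.

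For the second claim, apply this to $\operatorname{Coind}_{\mathfrak q}^Lk$. ∎

The next lemma will allow us to recognise $L_0$ from its action on $V$.

**Lemma 3.2.** *In the setting of §2.2, let $x\in\mathfrak a\setminus\mathfrak q$, let $z\in\mathfrak a$ act nontrivially on $A$, and let $f$ be a cubic polynomial. Then $f(x)z\ne0$ on every nonzero coinduced module. If $(\mathfrak a,\mathfrak q)=(L,L_0)$, then $f(x)z\neq0$ on every nontrivial simple module.*

*Proof.* Suppose $f(x)z$ kills the module $V\subset E$ in question. Elements of $\mathfrak a$ act on $E$ as first order differential operators with scalar symbols.

Consider all operators of order at most $4$ that kill $V$ and have scalar symbol in degree $4$. Their symbols form an $\mathfrak a$-submodule of the coinduced module $\operatorname{Sym}^4_A\operatorname{Der}A$. It contains the symbol of $x^3z$, which is nonzero because the vector field $x$ does not vanish at $\mathfrak m$. So one such operator has a symbol whose value $\sigma(\xi)$ at $\mathfrak m$ is nonzero.

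The constant coefficient operator $\sigma(\xi)$ then kills all $\mathfrak m$-adic leading terms of $V$. This is impossible if $V=E$.

In the second case we obtain $\sigma q_w=0$ modulo $(\xi_1^p,\dots,\xi_N^p)$ for every $w$ as in (3). This forces $p=7$ and $\deg q_w=3$. The degree $7$ elements of that ideal are seventh powers of linear forms. By unique factorisation, $\sigma=\xi^4$ for a linear form $\xi$, and every $q_w$ lies in $\xi^3\otimes U$.

In types W and S we can choose $w\in E_{(\ell-2)}$, so $\deg q_w\le 2$, a contradiction. In types H and K, the $q_w$ span an $\mathfrak{sp}_{2r}$-submodule of $\operatorname{Sym}^3T\otimes U$. Then $k\xi$ is a stable line in $T$, again a contradiction. ∎

### 3.3. Exceptional modules and function modules

The next calculation is of the kind used by Rudakov and by Shen [Sh].

**Lemma 3.3.** *Suppose $\operatorname{gr}E$ is not simple over $\bar S$. Then $U$ is trivial or fundamental over $\mathfrak{sl}_m$, respectively $\mathfrak{sp}_{2r}$. In type W, $U\cong\Lambda^jT^*$ for some $j$. Every exceptional module satisfies*
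$$\dim V<2^{m-1}p^N\le2^{N-1}p^N.\tag{4}$$

*Proof.* Let $m\ge2$ and $y=x_1$. In types W and S put $D_f=\partial_1(f)\partial_2-\partial_2(f)\partial_1$. In types H and K let $D_f$ be the Hamiltonian or contact field of $f$.

Then $e=D_{y^{(2)}}$ is a long root vector, and the coefficient of $e$ in $J(D_f)$ is $\partial_1^2f$. In type K one must replace $\partial_1$ by $\partial_1\pm y'\partial_m$, where $y'$ is conjugate to $y$. This makes no difference for the two functions used below.

Put $z_1=D_{x^{(\tau-\epsilon_1)}}$ and $z_2=D_{y^{(5)}}$, both in $\bar S$. Then
$$z_1z_2(1\otimes v)=z_1(y^{(3)}\otimes ev)=-x^{(\tau)}\otimes e^2v.\tag{5}$$
The other coefficients vanish, because they have degree $\ell$ and a torus weight different from that of $x^{(\tau)}$. So $\operatorname{gr}E$ is simple unless $e^2U=0$. Lemma 2.2 gives the first claim and (4).

In type W, with $h=x_1\partial_1$, we also have
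$$(x^{(\tau-\epsilon_1)}\partial_1)(x_1^{(3)}\partial_1)(1\otimes v)=x^{(\tau)}\otimes(h^2-h)v .$$
So $h^2=h$ on $U$, which gives $U\cong\Lambda^jT^*$. ∎

In type W, the constant $j$-forms generate $B^j=d\Omega^{j-1}$ for $j\ge1$, by Cartan's formula. Hence the exceptional modules are $B^1,\dots,B^m$, of dimensions $\binom{m-1}{j-1}(p^N-1)$. The first and last are the function modules.

We record a uniqueness statement.

**(U)** *If $V$ is a filtered $L$-module and $\operatorname{gr}V$ has exactly one nontrivial $\bar S$-composition factor, then $V/S_{(1)}V$ has at most one nontrivial $S_{(0)}$-composition factor.*

Indeed, $\operatorname{gr}(V/S_{(1)}V)$ is a quotient of the $\bar S_{>0}$-coinvariants of $\operatorname{gr}V$. Taking coinvariants is right exact. For a graded simple module, the coinvariants are its lowest component, which is simple over $\bar S_0$.

If $\dim U=1$, then $E$ and $\operatorname{gr}E$ each have exactly one nontrivial composition factor, by Lemma 3.1. So $E$ is simple unless it has a trivial submodule or quotient. By Frobenius reciprocity, that means $E\cong O$ or $E\cong O^*$.

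**Lemma 3.4.** *Let $V$ be the nontrivial composition factor of $O$. One of the following holds.*

1. *$V=O/k$ is not self-dual, and $S$ lies in the algebra C1.*
2. *$S$ is the algebra C2, and $V=O/k$ is symplectic.*
3. *$V$ is orthogonal, and $S$ lies in the algebra C3 determined by the unique line of $S$-invariant functionals on $O$.*

*Proof.* We have $O^*=\operatorname{Coind}\varepsilon$ for a character $\varepsilon$ of $L_0$. Since $S$ is perfect, $O/k$ has no invariants.

Suppose $\varepsilon=0$. Then there is a unique invariant functional $I$ up to scalars, and the form $I(fg)$ is nondegenerate. So $I$ is integration against a volume form on $O_N$, and $V=\ker I/(k\cap\ker I)$. This is case 3.

Suppose $\varepsilon\ne0$. Then $V=O/k$. If $m=1$, the form $\int f\,dg$ gives case 2.

Let $m\ge2$. Then $T^*$ is a composition factor of $V/S_{(1)}V$. In types W and K, the module $V^*/S_{(1)}V^*$ has the factor $\varepsilon$, which is nontrivial on $S_{(0)}$. In types S and H it has the factor $T^*\otimes\varepsilon$, because $S_{(1)}O^*\subset O^*_{(2)}$. By (U), $V\not\cong V^*$. ∎

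### 3.4. Twisted complexes and type S

In types S and H, put $\Omega_a=u^a\Omega$ for $a\in\mathbb F_p$. If $u=1$, we identify all these complexes and take $a=0$.

The $L$-submodule $O\cdot u^{-1}\omega$ of $\Omega$ is isomorphic to $u^{-1}O$ over $S$. Its fibre $\kappa$ is the trace or similitude character, and it is zero exactly when $u=1$. Every restricted character of $L_0$ lies in $\mathbb F_p\kappa$. Thus
$$\Omega_a^j=\operatorname{Coind}(\Lambda^jT^*\otimes(-a\kappa)).$$
By Lemma 3.3, every exceptional module is a composition factor of some $\Omega_a$.

For $a\ne0$ the complex $\Omega_a$ is acyclic, while $\dim H^j(\Omega)=\binom mj$ [Sk, Props. 1.9, 1.17]. Put $B_a^j=d\Omega_a^{j-1}$. Integration gives $(B^j_a)^*\cong B_{-a}^{m+1-j}$.

**Lemma 3.5.** *Let $S\subset\mathfrak g$ have type S, and let $V$ be exceptional but not a function module. Then $V\cong B^j$ with $2\le j\le m-1$, and $S\subsetneq W\subset\mathfrak g$.*

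*Proof.* Fix $2\le j\le m-1$. Let $F\subset B^j$ be generated over $\bar S$ by the constant forms. For $|I|=j-1$ and distinct $b,c\notin I$,
$$(\partial_c(g)\partial_b-\partial_b(g)\partial_c)(dx_b\wedge dx_I)=d(\partial_c(g)\,dx_I).$$
So $B^j/F$ lives in coefficient degrees $2,\dots,\ell-1$. It is killed by $\bar S_{\ell-2}$, hence by $\bar S$. But $\Omega^{j-1}$ has no trivial quotient, so $F=B^j$.

Now $\operatorname{gr}B_a^j$ consists of closed forms. So a nonzero submodule of $B_a^j$ has codimension at most $\binom mj$. The quotient is trivial by Lemma 3.1, hence zero as before. Thus $B_a^j$ is simple.

By (U), the module $B_a^j$ determines $\Lambda^jT^*\otimes(-a\kappa)$, hence $(j,a)$. The other nontrivial composition factors of $\Omega_a$ occur in modules coinduced from characters. So $V$ is one of these $B_a^j$.

If $a\ne0$, then $V$ is not self-dual and $p\mid\dim V$. This is impossible inside $\mathfrak g$, so $a=0$. If $V$ is self-dual, then $2j=m+1$ and $W$ preserves the form. ∎

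### 3.5. Type H

Let $\pi$ be the Poisson bivector. Let $\delta:\Omega^j_{a+1}\to\Omega_a^{j-1}$ be the Koszul–Brylinski differential [Br], the commutator of $d$ with contraction by $\pi$.

In Darboux coordinates, $\delta=\sum\pi^{bc}\iota_{\partial_b}\partial_c$. It commutes with $S$ and satisfies $\delta^2=0=d\delta+\delta d$. For $f\in uO$ we have $[\delta,f]=\iota_{D_f}$, where $D_f$ is the Hamiltonian field. Every element of $S$ is such a $D_f$.

Put $Q=d\delta$. Then $Q^2=0$, and Cartan's formula gives
$$Q(fv)=D_f\cdot v\qquad\text{whenever }dv=\delta v=0.\tag{6}$$

In Darboux coordinates $Q=\sum\partial_b\partial_c\otimes e^{bc}$. Here the $e^{bc}=e^{cb}$ are elements of $\mathfrak{sp}_{2r}$ acting on $\Lambda T^*$, and $e^{11}$ is a long root vector.

For a graded $\mathfrak{sp}_{2r}$-submodule $F\subset\Lambda T^*$, let $\Gamma_a(F)\subset\Omega_a$ be the coinduced submodule with fibre $F$. In Darboux coordinates it equals $\Omega_a\cap(\hat O\otimes F)$, since both are the largest $S$-submodule whose values at the origin lie in $F$. Hence $Q$ induces a map $\Gamma_{a+1}(U)\to\Gamma_a(U)$ for every subquotient $U$.

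The composition factors of $\Lambda T^*$ are trivial or fundamental. For the factor $V(\varpi_j)$ of $\Lambda^jT^*$, define
$$P_a^j=Q\,\Gamma_{a+1}(V(\varpi_j)),\qquad1\le j\le r.$$
An occurrence of $V(\varpi_j)$ in another exterior power only shifts $a$. On trivial factors, $Q$ is zero.

The following result was known for graded algebras [Sh]. For two variables, see [FSW] and [Gu].

**Proposition 3.6.** *The exceptional modules other than function modules are exactly the $P_a^j$ with $2\le j\le r$. If $u=1$, then $P^j_0$ is orthogonal for $j$ odd and symplectic for $j$ even.*

*Proof.* Put $U=V(\varpi_j)$.

*Simplicity.* Identity (6) descends to all $v\in P_a^j$. A nonzero submodule $V\subset P_a^j$ surjects onto $U$, so it contains an $O$-basis $v_i$ of $\Gamma_a(U)$. Therefore $P_a^j$ is spanned by the vectors $Q(fv_i)=D_fv_i$, for $f\in uO$.

The $f$ with $D_f\in S$ have codimension at most $2$. So $\dim P_a^j/V\le2\dim U\le2^m$, and this quotient is trivial by Lemma 3.1. Since $\Gamma_{a+1}(U)$ has no trivial quotient, $V=P_a^j$.

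*Completeness.* Put $K_a=\Omega_a\cap\ker d\cap\ker\delta$. The map $d$ embeds $\Omega_a/\ker d$ in $\ker d$, and $\delta$ embeds $\ker d/K_a$ in $K_{a-1}$. So every composition factor of $\Omega_a$ occurs in some $K_b$.

Take a composition series $F_i$ of $\Lambda T^*$. By (6),
$$S\cdot(K_b\cap\Gamma_b(F_i))\subset Q\Gamma_{b+1}(F_i).$$
So all nontrivial composition factors of $K_b$ are among the $P_a^j$. Also $P_a^1\subset d(u^aO)$, so $P_a^1$ is a function module whenever it is exceptional.

*Exceptionality.* The term $\partial_1^2\otimes e^{11}$ of $\operatorname{gr}Q$ gives
$$\dim P_a^j\ge\tfrac57\,p^N\operatorname{rk}(e^{11}|_U).$$
Thus $Q\ne0=Q^2$, and every $\Gamma_a(V(\varpi_j))$ is reducible. For $j\ge2$ the rank is at least $2$, so $\dim P_a^j>p^N$.

Suppose $j\geq 2$ and $P_a^j\cong\operatorname{Coind}U'$. By what we have just shown, $U'$ is neither one-dimensional nor fundamental. By (5), lifts of $z_1,z_2$ to $S$ have nonzero product on $\operatorname{Coind}U'$. But this product raises the filtration by $\ell$, so it kills $P_a^j$ by (2). This is a contradiction.

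*Forms.* Let $u=1$. Integration of the invariant form on $U$ gives a nondegenerate form $\langle\,,\rangle$ on $\Gamma_0(U)$, of sign $(-1)^j$. The leading terms of $Q$ and its adjoint $Q^*$ are opposite. So the endomorphism $Q+Q^*$ lowers the filtration by at most $1$.

The modules $T^*\otimes U$ and $U$ have no common weight. By Frobenius reciprocity, $Q+Q^*$ is therefore scalar. Both $Q$ and $Q^*$ are nilpotent, so $Q^*=-Q$. Hence $(Qv,Qw)=\langle v,Qw\rangle$ is a nondegenerate invariant form of sign $(-1)^{j+1}$. ∎

### 3.6. Two lemmas on subalgebras

**Lemma 3.7.** *If a restricted subalgebra $\mathfrak a\subset L$ is irreducible on a nontrivial $L$-module $V$, then $\mathfrak a+L_0=L$.*

*Proof.* Suppose not. The kernel $I$ of the surjection $O\to\operatorname{Coind}_{\mathfrak a\cap L_0}^{\mathfrak a}k$ is an $\mathfrak a$-stable ideal containing some $y\in\mathfrak m\setminus\mathfrak m^2$.

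The subalgebra $Z=\{D\in L:DO\subset I^2\}$ is normalised by $\mathfrak a$ and consists of nilpotent elements. By Engel's theorem and irreducibility, it kills $V$.

But $S_{(\ell-3)}O\subset O_{(\ell-2)}$ is killed by $y^3$, so it lies in $y^{p-3}O\subset I^2$. Thus $0\ne S_{(\ell-3)}\subset Z$, contradicting the faithfulness of $S$ on $V$. ∎

**Lemma 3.8.** *If $e\in S\setminus L_0$ and $e^p=0$, then the centraliser of $e$ in $S$ lies in $[e,S]$.*

*Proof.* Let $h\in S$ commute with $e$. It suffices to write $h=[e,[e,w]]$ with $w$ normalising $S$.

The algebra $W$ is a coinduced module. So is the full contact algebra, which is isomorphic to $W$ modulo the contact distribution. Both are free over $k[e]/(e^p)$. This settles types W and K.

In types S and H, the map $D\mapsto\iota_D\omega$ identifies $\tilde S$ with the closed forms of a fixed degree in $u\Omega$. It sends $S$ into the exact forms.

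By freeness, choose $y\in\mathfrak m$ with $e(y)=1$. Then $u\Omega$ is the tensor product of the de Rham complex of $k[y]/(y^p)$ with the subcomplex $C$ killed by $e$ and $\iota_e$. An exact $e$-invariant form can therefore be written as $d(\alpha+y\beta)$, with $\alpha,\beta\in C$. It equals $e^2\cdot d(y^2\alpha/2+y^3\beta/6)$, which supplies $w\in\tilde S$. ∎

## 4. Every maximal subalgebra is on the list

Let $M\subset\mathfrak g$ be maximal. It is self-normalising, hence restricted. If $M=\operatorname{Lie}X$ with $X$ connected, then $X$ is maximal connected, by dimension.

If $M$ is reducible, it is the stabiliser of a subspace. In the presence of a form, this subspace can be taken totally singular or nondegenerate. So $M$ has the form $\operatorname{Lie}X$. Assume from now on that $M$ is irreducible.

**Ideals.** Let $I\ne0$ be an ideal of $M$, and let $B\subset\operatorname{End}V$ be the unital algebra it generates. The PBW filtration shows that all $I$-composition factors of $V$ are isomorphic. So proper ideals of $B$ are nilpotent, and none but $0$ is $M$-stable. By (Q2), $B\cong\operatorname{Mat}_b\otimes O_d$.

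If $d>0$, then $V$ is imprimitive, and the centre $O_d$ of $B$ is stable under taking adjoints. Its skew elements lie in $\mathfrak m$ and generate an $M$-stable ideal, so they vanish. By Lemma 2.1, $M$ is a wreath subalgebra.

If $d=0$, then $b>1$. If also $b<\dim V$, then $M=N_{\mathfrak g}(B)$ is the Lie algebra of a tensor product subgroup.

Otherwise every nonzero ideal is irreducible. A minimal ideal is then nonabelian, so it has the form $S\otimes O_c$ by (Q2). The elements of $S\otimes\mathfrak m$ are ad-nilpotent in the centreless restricted algebra $M$, so they are nilpotent on $V$. Irreducibility forces $c=0$.

Thus $M=N_{\mathfrak g}(S)\subset\operatorname{Der}S$, with $S$ simple and irreducible. The $p$-closure of $S$ in $\mathfrak g$ is its minimal $p$-envelope.

**Classical $S$.** By (Q3), the action integrates to a simple subgroup $X\subset G$. By (Q1) and dimension, $M=\operatorname{Lie}X$.

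**Cartan type $S$, with $V=\operatorname{Coind}_{L_0}^LU$.** We show that $M$ is a wreath subalgebra, using (1) and Lemma 2.1.

If $\operatorname{gr}V$ is simple, then $V/S_{(1)}V=U$ is the unique simple $M_0$-quotient of $V$. So $V=\operatorname{Coind}_{M_0}^MU$, and $V\cong V^*$ gives $U^\dagger\cong U$.

Otherwise $S$ is not graded, so it has type S or H. By Lemma 3.3 and §§3.4–3.5, $\dim U=1$. Hence $V/S_{(0)}V\ne0$, and it has a one-dimensional $M_0$-quotient $\chi$. Then
$$V\cong\operatorname{Coind}_{M_0}^M\chi\cong\operatorname{Coind}_{M_0}^M\chi^\dagger.$$
Both $T^*\otimes\chi$ and $T^*\otimes\chi^\dagger$ occur in $V/S_{(1)}V$. By (U), $\chi=\chi^\dagger$.

**Cartan type $S$, with $V$ exceptional.** If $S$ preserves a bilinear form, then $M$ preserves it up to scalars, and hence exactly, by the trace condition. So $V$ is not self-dual when $\mathfrak g=\mathfrak{sl}(V)$.

Suppose neither $V$ nor $V^*$ is in the table. Lemmas 3.3–3.5 and Proposition 3.6 then give $S\subsetneq S'\subset\mathfrak g$, where $S'$ is $W$, $W_N$ or an algebra C3.

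By (1), $M$ acts by derivations on $O=\operatorname{Coind}_{M_0}^Mk$. It normalises $W=O\cdot S$ and the space of $S$-invariant functionals. The resulting action on $V$ agrees with the given one modulo scalars, by Schur's lemma. So $M\subsetneq N_{\mathfrak g}(S')\subsetneq\mathfrak g$, a contradiction.

**The exclusions are not maximal.**

* The Steinberg module has a unique simple quotient over a Borel subalgebra of $\operatorname{Lie}X$. By dimension, it is coinduced from that quotient. By Lemma 2.1, $\operatorname{Lie}X$ lies in a wreath subalgebra, necessarily properly.
* For highest weight $p-2$, we have $\mathfrak{sl}_2\subsetneq W_1\subsetneq\mathfrak{sp}(O_1/k)$.
* For an orthogonal plane $U$, the algebra $\mathfrak w(U,d)$ lies in a Levi subalgebra.
* For $p=7$, $\operatorname{Lie}G_2$ has a maximal subalgebra $W_1$ [HS]. It fixes no line in the self-dual $7$-dimensional module, since line stabilisers have dimension at least $8$. Nontrivial simple $W_1$-modules have dimension $6$ or $7$, so this module is simple and coinduced. Thus $\mathfrak w(k,1)\subsetneq\operatorname{Lie}G_2\subsetneq\mathfrak{so}_7$.

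This proves one half of Theorem A. For the converse, we place each listed subalgebra in a maximal subalgebra $M'$, which is now known to be on the list, and prove equality. If $M'$ is of type (C), we write $M'=N_{\mathfrak g}(S')$ and use primes for its data. By (1), every perfect subalgebra of $M'$ then lies in $S'$.

## 5. The subalgebras (A) are maximal

Let $\tilde X$ be simply connected and semisimple. Call a simple $\tilde{\mathfrak s}$-module $\boxtimes_i V(\mu_i)$ *tame* if no $V(\mu_i)$ is a Steinberg module or the $A_1$-module $V(p-2)$.

**A tame module is primitive.** Suppose it is coinduced from $\mathfrak q\neq\tilde{\mathfrak s}$, and choose a factor of $\tilde{\mathfrak s}$ not contained in $\mathfrak q$. The conjugates of each simple root vector $e_\alpha$ of this factor span it. So some conjugate lies outside $\mathfrak q$, and $e_\alpha$ acts freely. The $\alpha$-string through the highest weight gives $\mu_\alpha=p-1$ for every such $\alpha$, contrary to tameness.

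**Proposition 5.1.** *Let $\varphi:\tilde{\mathfrak s}\to\mathfrak{gl}(V)$ be tame, and let $X$ be the image of $\tilde X$. Let $Y\subset GL(V)$ be connected semisimple, with no nonzero scalars in $\operatorname{Lie}Y$. If $\varphi(\tilde{\mathfrak s})\subset\operatorname{Lie}Y$, then $X\subset Y$.*

*Proof.* It suffices to find a homomorphism $\tilde X\to Y$ with differential $\varphi$, since a simple $\tilde{\mathfrak s}$-module extends uniquely to $\tilde X$.

We use induction on $\dim Y$. By irreducibility, $\operatorname{Lie}Y$ has trivial centre, so it equals the Lie algebra of the adjoint group. Also $\varphi(\tilde{\mathfrak s})$ lies in no proper parabolic subalgebra.

*$Y$ is not simple.* Write $V=\bigotimes V_i$ according to the factors of $Y$. By (Q3), each factor of $\tilde{\mathfrak s}$ acts nontrivially on at most one $V_i$. So the $V_i$ are tame, and induction applies to each projection.

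*$Y$ is exceptional.* If $\varphi$ is onto, then $X$ and $Y$ both equal the connected normaliser of $\operatorname{Lie}Y$ in $SL(V)$. Otherwise apply (Q5) to a maximal subalgebra containing the image.

An ideal $\mathfrak{sl}_2\otimes O_1$ cannot act semisimply, so it would make $V$ imprimitive, as in §4. A nontrivial primitive $W_1$-module has dimension $p-1=h$, which is too small for $Y$. So the image lies in the Lie algebra of a proper semisimple subgroup, and induction applies.

*$Y$ has type A–D, with natural module $E$.* First exclude type A with $p\mid\dim E$. Then $E$ is a restricted $\tilde{\mathfrak s}$-module. It is simple, or an orthogonal sum of simple modules. By (Q3) it integrates to $\tilde X$, preserving the form. Simple connectedness gives the required map to $Y$.

Now let $\operatorname{Lie}Y=\mathfrak{pgl}(E)$ with $p\mid\dim E$. By (Q1), $\varphi$ lifts to an irreducible representation $\tilde{\mathfrak s}\to\mathfrak{sl}(E)$, with some $p$-character $\chi$. If $\chi=0$, we integrate as before. Suppose $\chi\ne0$ on a factor $\tilde{\mathfrak s}_1$. This factor acts nontrivially on $V$.

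Assume it has rank at least $2$. Given a simple root $\alpha$, choose a root $\beta$ such that $\gamma=\alpha+\beta$ is a root and $\alpha+\gamma$ is not. After conjugation, $\chi(e_\gamma)\ne0$, so $e_\gamma$ is invertible on $E$. A multiple $t$ of $e_\beta e_\gamma^{-1}$ then satisfies $[e_\alpha,t]=1$.

If $h$ commutes with $e_\alpha$, then
$$h=[e_\alpha,[e_\alpha,t^2h/2]]\in[e_\alpha,\mathfrak{sl}(E)].$$
Lemma 2.3 now contradicts tameness.

Finally, assume $\tilde{\mathfrak s}_1=\mathfrak{sl}_2$. Choose a standard basis with $\chi(e)\ne0$. Then $e$ is invertible, so the eigenvalues of $h$ on $E$ form a coset of $\mathbb F_p$, with equal multiplicities. Thus $h$ is conjugate in $\mathfrak{pgl}(E)$ to all its $\mathbb F_p^\times$-multiples. Its set of eigenvalues on $V$ is therefore $\mathbb F_p^\times$-stable. This forces $\mu_1\ge p-2$, contrary to tameness. ∎

Now let $X$ be as in (A).

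If $X$ is parabolic, then $\operatorname{Lie}X$ is maximal by the root space decomposition. Suppose $X$ stabilises a decomposition $V_1\perp V_2$. Neither summand is an orthogonal plane, as $X$ is maximal. So $\mathfrak g/\operatorname{Lie}X\cong V_1\otimes V_2$ is simple, and $\operatorname{Lie}X$ is maximal.

In the remaining cases of (Q4), $V$ is tame. Let $\mathfrak s$ be the image of $\tilde{\mathfrak s}$, and let $M'\supset\operatorname{Lie}X$ be maximal. If $M'$ is of type (A), Proposition 5.1 gives equality. Type (B) is excluded by primitivity.

Suppose $M'$ is of type (C). Then $\mathfrak s\subset S'$, and $\mathfrak s\not\subset L_0'$ by Lemma 3.7. Each possibility for $X$ is contradictory.

* If $X$ is a tensor product, its root vectors have cube zero. By Lemma 3.2 they all lie in $L_0'$.
* If $X$ has type $A_1$, then $\dim V\le p-2$. Exceptional modules have dimension at least $p-1$.
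* If $X$ is simple of rank at least $2$, every $e_\alpha$ has a conjugate outside $L'_0$. Lemmas 3.8 and 2.3 make $V$ the Steinberg module.

Hence $\operatorname{Lie}X$ is maximal.

## 6. The subalgebras (B) are maximal

Let $\mathfrak w=\mathfrak w(U,d)$ be as in (B). It is perfect and is generated as an ideal by $W_d$. It is irreducible: use Lemma 3.3 if $\dim U=1$, and otherwise note that $\mathfrak{cl}(U)\otimes O_d$ generates $\operatorname{End}U\otimes O_d$. Let $M'\supset\mathfrak w$ be maximal.

**$M'$ of type (A).** The algebra $\mathfrak w$ contains a nonzero element of square zero and rank at most $2$. If $\dim U>1$, take a long root vector tensored with $y^{\rm top}$. Otherwise take $y^{\rm top}\partial_1$.

Suppose $M'$ preserves a tensor decomposition $V_1\otimes V_2$. Then $W_d$ acts nontrivially on both factors, so $\dim V_i\ge4$. A nonzero nilpotent element of $M'$ has rank at least $\min\dim V_i$, a contradiction.

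So $M'$ is the Lie algebra of a simple group. Since $p\mid\dim V$, Lemma 2.2 leaves only $G_2$ with $\dim V=p=7$. That case was excluded.

**$M'$ of type (B) or (C).** Put $\mathfrak w_0=\mathfrak{cl}(U)\otimes O_d+(W_d)_{(0)}$, of codimension $d$, and put $z=y^{\rm top}\partial_1$.

We claim that $\mathfrak w_0$ is generated by elements $x$ with $f(x)z=0$ for some cubic $f$. Root vectors tensored with functions have cube zero. The image of $z$ lies in the top two degrees of $V$, and each monomial field in $(W_d)_{(0)}$ satisfies a cubic equation there. This proves the claim.

By Lemma 3.2, $\mathfrak w_0$ stabilises the maximal ideal of the commutative algebra attached to $M'$.

If $M'=\mathfrak w(U',d')$, this gives $d'\le d$. Since $W_d$ embeds in $W_{d'}$, we have $d'=d$. So $M'=\mathfrak w$ by dimension.

If $M'$ is of type (C), Lemma 3.7 gives $N'\le d$. Then $W_d\subset\mathfrak w\subset S'\subset W_{N'}$ are all equal, and $L_0'=\mathfrak w_0$. So $V$ is coinduced from $L'_0$, a contradiction.

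## 7. The subalgebras (C) are maximal

Let $(S,V)$ be as in (C), and embed $V\subsetneq E=\operatorname{Coind}U$ with $U$ simple. Call $x\in L$ *small* if $f(x)z=0$ on $V$ for some cubic $f$ and some $0\ne z\in S$.

**Lemma 7.1.** *Let $\mathfrak q\subsetneq L$ be a restricted subalgebra that contains all small elements and satisfies $p^{\operatorname{codim}\mathfrak q}\le\frac74\dim V$. Then $\mathfrak q=L_0$.*

*Proof.* By Lemma 3.1, it suffices to show $L_0\subset\mathfrak q$.

*Type W.* Take $z$ of degree $\ell-1$. By (2), its image lies in the degree $\ell-1$ part of $V$. On this space $L_{(1)}$ acts as zero, and each $x_i\partial_j$ satisfies a cubic equation. So $L_0$ is spanned by small elements.

*Case C3 with $N\ge3$.* A nonzero $z\in S_{(\ell-2)}$ maps $O$ into $O_{(\ell-1)}$. This space is killed by $x^3$ whenever the linear part of $x\in L_0$ is zero or a root vector. Such $x$ generate $L_0$.

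*Types H and K.* Let $R\subset L_0$ consist of the elements acting as scalars on $T$. A nonzero $z\in S_{(\ell-3)}$ maps $V$ into $V\cap E_{(\ell-3)}$. By (2), this space has at most three filtration layers, and $R$ acts by scalars on each. So $R\subset\mathfrak q$.

Suppose $\mathfrak q\not\subset L_0$. Then $\operatorname{gr}\mathfrak q$ contains $\bar S_{>0}$ and a nonzero element of negative degree. If that degree is below $-1$, bracket with a suitable field $D_{x_i^{(p^j+1)}}$, or in type K with $D_{x_1x_m^{(p^j)}}$. In all cases we obtain $0\ne\partial\in\bar S_{-1}\cap\operatorname{gr}\mathfrak q$.

Since $[\partial,\bar S_1]=\bar S_0$, the algebra $\operatorname{gr}\mathfrak q$ contains $\bar S$ and its $p$-closure. Together with $R\subset\mathfrak q$, this gives $\mathfrak q=L$, a contradiction.

So $R\subset\mathfrak q\subset L_0$. Let $c$ be the codimension of $\mathfrak q$ in $L_0$. Then
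$$p^c<\tfrac74\dim U\le\tfrac74\cdot2^{2r-1}<7^r,$$
so $c<r$. Tori in $W_c$ have dimension at most $c$ [St, §7.5]. Hence the transitive action of $L_0/R\cong\mathfrak{sp}_{2r}$ on $O_c$ is trivial, and $c=0$. ∎

Now let $M'\supset N_{\mathfrak g}(S)$ be maximal.

**$M'$ is not of type (B).** Otherwise $V$ is coinduced from a proper subalgebra $\mathfrak q\subset L$. Lemmas 3.2 and 7.1 give $\mathfrak q=L_0$. But $V$ is exceptional.

**$M'$ is not of type (A).** A tensor decomposition would give $\dim V\ge(\frac47p^N)^2$, contrary to (4). So suppose $M'=\operatorname{Lie}Y$ with $Y$ simple, and $V=V(\mu)$.

By the self-duality condition in (C), $Y$ is not $SL(V)$, $Sp(V)$ or $SO(V)$. If $N=1$, then $x^{(p-1)}\partial$ has rank one, contradicting Lemma 2.2.

Let $N\ge2$. By (2), elements of $S_{(\ell-3)}$ have square zero. So $\langle\mu,\theta^\vee\rangle=1$ by Lemma 2.2. There are three cases.

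* *$Y$ is exceptional.* Then $\dim V\in\{7,26,27,56\}$. Lemma 3.1 gives $N=2$. The table then gives $\dim V\in\{p^2-1,p^2-2\}$, a contradiction.
* *$Y$ has type $A_{n-1}$ with $p\mid n$.* Then $V=\Lambda^jk^n$, and $p\mid j$ because $\mathfrak g$ contains no nonzero scalars. Also $n^2\ge p^N$, since $S\subset\mathfrak{psl}_n$. So $n\geq14$ and $\dim V\ge\binom n7>n^3\ge p^{3N/2}$, contrary to (4).
* *$Y$ is any other group of type A–D.* Its natural module is a restricted $L$-module, of dimension $n\ge\frac47p^N\ge28$. The Weyl orbit of $\mu$ has at least $n(n-2)/2>p^{2N}/7$ elements, contrary to (4).

**If $M'=N_{\mathfrak g}(S')$ is of type (C), then $S'=S$.** We have $S\subset S'$ and $L\subset L'$. By Lemma 3.7, $L\cap L_0'$ has codimension $N'$ in $L$. By Lemmas 3.1 and 3.2 for $S'$, it satisfies the hypotheses of Lemma 7.1. Therefore
$$L\cap L'_0=L_0,\qquad N'=N,\qquad O'\cong O\ \text{ as algebras with }L\text{-action}.\tag{7}$$

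If $S'$ is in C2, C5 or C6, then $\dim S'/S\le2$. By Lemma 3.1, $S$ acts trivially on this quotient. So $S$ is an ideal, and $S=S'$.

If $S'$ is in C1 or C3, then $V$ is a function module for $S$ too. The type of $\mathfrak g$ puts $S$ in the same row. In C1, both algebras equal $\operatorname{Der}O$. In C3, they preserve the same functional. So $S=S'$.

It remains to treat $S'$ in C4, where $V=B^j$ in $m'$ variables. Then $\dim V>p^N$, so $S$ is in C4, C5 or C6. We may replace $j$ by $m'+1-j$ by dualising.

Put $b=\binom{m'-1}{j-1}\ge2$. Let $U_1$ be any nonzero $L_0$-submodule of $\Lambda^jT'$. Then $V$ embeds in $\operatorname{Coind}U_1^*$. So $p^N\dim U_1\ge b(p^N-1)$. Since $b<p^N$, this gives
$$\dim U_1\ge b.\tag{8}$$

By (7), $T$ is an $L_0$-submodule of $T'$, of dimension $t\ge2$. Suppose $t<m'$, and take $j>m'/2$.

* If $j\le t$, then $\Lambda^jT$ has dimension at most $\binom{m'-1}j<b$.
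* If $j>t$, then $\Lambda^tT\wedge\Lambda^{j-t}T'$ has dimension $\binom{m'-t}{m'-j}<b$.

Both contradict (8). Hence $T=T'$, which excludes type K.

In type H, $m'$ is now even, so we may take $j$ even. The $(j/2)$-th divided power of the Poisson bivector spans a stable line in $\Lambda^jT$. This contradicts (8).

So $S$ has type W and $m=m'$. Then $S=S'$ by dimension. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

**Type A.** By (Q4), family (A) gives finitely many classes. Family (B) does not occur.

In family (C), Lemma 3.1 bounds $N$. Since $V$ is not self-dual, Proposition 3.6 shows that $S$ has type W, type K, or type H with $u\notin O$. For fixed $(m,\underline n)$, Skryabin's classification gives only finitely many algebras of the last kind: these come from the forms of the second type in [Sk] and [St, Ch. 6]. Each $L$ has finitely many simple restricted modules. So there are finitely many classes.

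**Types B, C and D.** For $\mathbf t\in k^r$, consider on $O_{2r}$ the symplectic form
$$\omega_{\mathbf t}=\sum_{i=1}^r\bigl(1+t_i^p\,x_i^{p-1}y_i^{p-1}\bigr)\,dx_i\wedge dy_i,$$
with Hamiltonian algebra $S_{\mathbf t}$. That Hamiltonian algebras occur in infinite families was first observed by Kac; see [PS, §1].

Assume $t_1,\dots,t_{r-1}\ne0$. Put $s=1$ if $t_r\ne0$, and $s=2$ otherwise.

*Dimensions.* Regard $\Omega$ as a module over the exterior algebra generated by $d$ and $\delta$. It is the tensor product of $r$ such modules in two variables. Each free summand contributes one to the rank of $Q=d\delta$, and $Q$ vanishes on the non-free part.

In two variables, $Q$ is nonzero only on $\Omega^1$. Also $\delta\Omega^1=\{f:\int f\omega=0\}$, which contains $1$ exactly when $t_i=0$. So $Q$ has rank $p^2-1$ if $t_i\ne0$, and $p^2-2$ if $t_i=0$.

The non-free part therefore has graded dimension $(1+q)^2$ or $2(1+q)^2$, respectively. In the first case $d$ and $\delta$ vanish on it, since each has four-dimensional cohomology.

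Tensoring with a free module gives a free module. So the non-free part of $\Omega$ in $2r$ variables has graded dimension $s(1+q)^{2r}$. It follows that
$$\dim Q\Omega^j=\binom{2r-2}{j-1}(p^{2r}-s).$$

For $r=2$ we have $\Lambda^2T^*=V(\varpi_2)\oplus k$. For $r=3$ we have $\Lambda^3T^*=V(\varpi_3)\oplus V(\varpi_1)$. By Proposition 3.6 and Theorem A, the normaliser of $S_{\mathbf t}$ is maximal in $\mathfrak g$ in the following cases, for every $t\in k^\times$.

| $\mathbf t$ | module | $\mathfrak g$ |
|---|---|---|
| $(1,t,0)$ | $P^3_0$ | $\mathfrak{so}_{5(p^6-2)}$ |
| $(1,t)$ | $P^2_0$ | $\mathfrak{sp}_{2(p^4-1)}$ |
| $(1,t,1)$ | $P^3_0$ | $\mathfrak{so}_{5(p^6-1)}$ |

*Non-conjugacy.* Suppose the normalisers of $S_{\mathbf t}$ and $S_{\mathbf t'}$ are conjugate. Then so are their socles. By (7), an automorphism of $O_{2r}$ carries $S_{\mathbf t}$ to $S_{\mathbf t'}$.

By Frobenius reciprocity, each algebra preserves a unique line of $2$-forms. So this automorphism carries $\omega_{\mathbf t}$ to a multiple of $\omega_{\mathbf t'}$.

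A closed $2$-form canonically determines two elements of $\Lambda^2(\mathfrak m/\mathfrak m^2)$. One is its value at the origin. The other is the preimage of its cohomology class under the semilinear Cartier isomorphism
$$df\wedge dg\mapsto[f^{p-1}g^{p-1}\,df\wedge dg].$$
For $\omega_{\mathbf t}$, these elements are $\sum dx_i\wedge dy_i$ and $\sum t_i\,dx_i\wedge dy_i$.

The eigenvalues of this pencil determine $\mathbf t$ up to permutation and a common scalar. Hence each of the three families contains infinitely many conjugacy classes. ∎
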